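\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ter}{\operatorname{Ter}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\snk}{\mathsf{t}}
\newcommand{\add}{\mathsf{add}}
\newcommand{\prune}{\mathsf{prune}}
\newcommand{\old}{\mathsf{old}}
\newcommand{\act}{\mathsf{act}}
\newcommand{\dead}{\mathsf{dead}}
\newcommand{\Far}{\mathrm{Far}}
\newcommand{\Miss}{\mathrm{Miss}}
\newcommand{\Blk}{\mathrm{Block}}

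\title{Length-Constrained Expander Decompositions with Optimal Slack,\\ in Work and Depth Independent of the Length Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A length-constrained expander decomposition lengthens a few edges so that nodes within distance $h$ can exchange flow with low congestion along paths of length $hs$. Haeupler, Hershkowitz and Tan compute decompositions with cut slack $n^\eps$ and length slack $s=\exp(\poly(1/\eps))$. Both the work and the depth of their algorithm grow polynomially with $h$.

\smallskip
We remove the dependence on $h$ from both work and depth, and we reduce the length slack to $s=O(1/\eps)$, which is optimal up to a constant factor. Our randomized algorithm has work $m^{1+o(1)}n^\eps$ and depth $n^{\eps+o(1)}$, handles general lengths and capacities, and works for all $\eps=\Omega(\sqrt{\log\log n/\log n})$. Its main ingredients are: (1) a random clustering process, made of single-commodity flows, whose routes have low congestion in expectation and (2) a pricing scheme that keeps these routes short after the decomposition is applied.
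\end{abstract}

\section{Introduction}

Expander decompositions reduce problems on arbitrary graphs to problems on graphs in which every reasonable demand has a low-congestion routing \cite{SW19}. They say little about how long the routing paths are, which limits their use for problems involving distances or costs.

\subsection{Length-Constrained Expanders and Expander Decompositions}

Haeupler, R\"acke and Ghaffari \cite{HRG22} added lengths to this framework. Informally, a node-weighting $A$ is \emph{$(h,s)$-length $\phi$-expanding} if any demand between nodes within distance $h$, in which each node $v$ sends and receives at most $A(v)$, can be routed with congestion about $1/\phi$ along paths of length $hs$. A decomposition is a set of length increases, of total size $\kappa\cdot\phi|A|$, after which $A$ is expanding. Its quality is measured by the \emph{length slack} $s$ and the \emph{cut slack} $\kappa$.

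Decompositions with $\kappa=s\cdot n^{O(1/s)}$ always exist \cite{BHHT25}. The main theorem of Haeupler, Hershkowitz and Tan \cite{HHT24} computes one with
\[
\kappa=n^{\eps},\qquad s=\exp(\poly(1/\eps)),\qquad\text{work } m\cdot\tilde O(n^{\poly(\eps)}\poly(h)),\qquad\text{depth } \tilde O(n^{\poly(\eps)}\poly(h))
\]
for $\eps>1/\log^{1/c}n$, where $c$ is a large constant. This leaves two gaps. The length slack is exponentially larger than what exists, and the algorithm is fast only when $h$ is small.

\subsection{Our Contributions}

We close both gaps with one algorithm. Formal definitions are in Sections~\ref{sec:notation} and~\ref{sec:prelim}.

\begin{restatable}{theorem}{mainThm}\label{thm:main}
There is a constant $c$ for which the following holds. Given a graph $G$ with edge lengths and capacities, a node-weighting $A$, $h\ge1$, $\phi>0$ and $\eps\in[c\sqrt{\log\log n/\log n},\,1]$, a randomized algorithm computes, with high probability, a $(\le h,s)$-length $\phi$-expander decomposition for $A$ with cut and length slack
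\[
\kappa=n^\eps\qquad\qquad s=O(1/\eps)
\]
in work $m^{1+o(1)}\cdot n^\eps$ and depth $n^{\eps+o(1)}$.
\end{restatable}

\noindent This improves on \cite{HHT24} in three ways.
\begin{enumerate}
\item \textbf{Work and Depth Independent of $h$:} The bounds hold for every polynomially bounded $h$. For constant $\eps$, rescaling $\eps$ gives work $O(m^{1+\eps})$ and depth $O(n^\eps)$, even when short paths have polynomially many edges.
\item \textbf{Optimal Trade-Off:} Cut slack $n^\eps$ forces length slack $\Omega(1/\eps)$, regardless of running time (Theorem~\ref{thm:lower}).
\item \textbf{Wider Range:} The cut slack can be as small as $2^{O(\sqrt{\log n\log\log n})}$.
\end{enumerate}
As in \cite{HHT24}, the guarantee covers all length bounds $h'\le h$ at once, and the routing paths are short \emph{after} the decomposition is applied.

Two things are not achieved. First, \cite{HHT24} also outputs an explicit witness made of embedded routers. We do not. Our certificate is an oblivious routing given as the expectation of a random flow that can be sampled within the bounds above. Second, decompositions with cut slack $n^{O(1/s)}\poly(\log n)$ exist for $s$ up to $\log n$, and our algorithm matches this only for $s=O(\sqrt{\log n/\log\log n})$.

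The proof has to answer three questions.
\begin{quote}
\textbf{Challenge 1:} \emph{How can expansion be certified with paths of length $O(h/\eps)$?}\\
\textbf{Challenge 2:} \emph{How can these paths stay short while the graph is being cut?}\\
\textbf{Challenge 3:} \emph{How can we avoid paying for the number of edges on a path?}
\end{quote}

\subsubsection{Overcoming Challenge 1: Low Congestion in Expectation}

\paragraph*{The Previous Approach.} The algorithm of \cite{HHT24} builds routers by a cut-matching game \cite{KRV09,HHG25}, which in turn calls for smaller decompositions. Each level of this recursion multiplies the length slack.

\paragraph*{Techniques.} We grow clusters as in the spanner algorithm of Baswana and Sen \cite{BS07}, with flows in place of edges. At each of $O(1/\eps)$ levels, a cluster survives with probability $1/K$, where $K=n^{\Theta(\eps)}$, and nodes join surviving clusters along paths of length $O(h)$. Each level therefore only \emph{adds} $O(h)$ to the radius. One outcome of this process, which we call a \emph{run}, is badly congested near the cluster centers. However, a cluster grows by a factor of about $K$ only when it survives, so the \emph{expected} congestion is low. Our routing is the average over all runs, and we never write it down.

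\subsubsection{Overcoming Challenge 2: Prices and Phases}

\paragraph*{The Issue.} Cutting edges makes some routes too long. Replacing these routes requires new cuts, and this can continue for a long time.

\paragraph*{Techniques.} We lengthen each edge by a price that depends on its expected load, and we change flows in small steps, as in \cite{AK09}. A potential argument shows that little changes in a randomly chosen round. We freeze the prices at that round and begin a new \emph{phase}, in which flows may be more congested by a polylogarithmic factor. The new prices then disturb few of the old routes, and the remaining work shrinks by a factor $K$ per phase. Phases resemble the epochs of \cite{HHT24}, but all of them together cost only a constant factor in length.

\subsubsection{Overcoming Challenge 3: Testing Pairs Instead of Edges}

\paragraph*{The Issue.} A path with many edges may be blocked in every run, each time at a different edge. Estimating this edge by edge would take about $h$ samples.

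\paragraph*{Techniques.} We add the average of a few sampled dual cuts to the lengths, and analyze its effect on pairs of nodes. A neighborhood cover reduces each short path to $O(\log n)$ such pairs. For the flows themselves we use the parallel min-cost flow algorithm of \cite{HJLSW25}, from which we extract dual cuts and implicitly represented paths.

\section{Additional Related Work}

Length-constrained expander decompositions underlie constant-approximate multi-commodity flow \cite{HHLRS24}, dynamic distance oracles \cite{HLS24} and fault-tolerant distance labels \cite{HLRS26}. The vertex-capacitated decomposition of \cite{HJLSW25} keeps the $\poly(h)$ factors. Its length slack is doubly exponential in $1/\eps$, and its authors note the difference from the bound stated in \cite{HHT24}. Polynomial-time constructions appear in \cite{HLRS26,Lon26}. They also do not reach the existential trade-off.

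\section{Notation and Conventions}\label{sec:notation}

\paragraph*{Graphs.} $G=(V,E)$ is undirected, with $n$ vertices, $m$ edges and no isolated vertices. Lengths $\ell_e$ and capacities $U_e$ are positive integers; an edge of capacity zero can be cut for free. A node-weighting is a nonzero map $A:V\to\mathbb Z_{\ge0}$, and $|A|=\sum_vA(v)$. For $x:E\to\mathbb R_{\ge0}$, let $\vol(x)=\sum_eU_ex_e$ and let $\dist_x$ be distance under lengths $x$. If walk $P$ uses edge $e$ exactly $\chi_P(e)$ times, then $x(P)=\sum_e\chi_P(e)x_e$.

\paragraph*{Polynomial Size Objects.} As in \cite{HHT24}, all inputs are polynomially bounded. We take $h$ to be an integer and fix $N\le n^{O(1)}$ bounding $n$, $h$, $|A|$ and $\sum_eU_e$. We assume $N$ is large and ignore rounding to polylogarithmically many bits. ``With high probability'' means with probability $1-N^{-c'}$ for any desired constant $c'$.

\paragraph*{Flows and Demands.} A flow $f$ assigns values $f(P)\ge0$ to walks, and $\val(f)$ is their sum. Its congestion is $\max_e\sum_Pf(P)\chi_P(e)/U_e$. It is feasible if this is at most $1$. A demand $D:V\times V\to\mathbb R_{\ge0}$ is \emph{$A$-respecting} if each $v$ sends at most $A(v)$ and receives at most $A(v)$. It is \emph{$h$-length} if it is supported on pairs within distance $h$.

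\section{Preliminaries}\label{sec:prelim}

\subsection{Length-Constrained Expander Decompositions}

An \emph{$H$-length moving cut} is a map $C:E\to\{0,\frac1H,\frac2H,\dots,1\}$. Its size is $|C|=\vol(C)$, and $G-C$ is $G$ with lengths $\ell+HC$. It \emph{separates} the pairs whose distance in $G-C$ exceeds $H$.

\begin{definition}[\cite{HRG22,HHT24}]
$A$ is \emph{$(h,s)$-length $\phi$-expanding} if, for every $A$-respecting $h$-length demand $D$, every $hs$-length moving cut $C'$ separates at most $|C'|/\phi$ units of $D$. A \emph{$(\le h,s)$-length $\phi$-expander decomposition} with cut slack $\kappa$ is an $hs$-length moving cut $C$ with $|C|\le\kappa\phi|A|$ such that $A$ is $(h',s)$-length $\phi$-expanding in $G-C$ for all $h'\le h$.
\end{definition}

We need only the easy direction of the routing characterization in \cite{HRG22}.

\begin{lemma}\label{lem:route}
If every $A$-respecting $h$-length demand can be routed with congestion $1/(2\phi)$ on walks of length at most $hs/2$, then $A$ is $(h,s)$-length $\phi$-expanding.
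\end{lemma}
\begin{proof}
Each flow walk $P$ of a pair separated by $C'$ has $C'(P)>1/2$. The sum of $f(P)C'(P)$ over all walks is at most $|C'|/(2\phi)$.
\end{proof}

We may assume $1/(2N)\le\phi\le N$. For smaller $\phi$ the empty cut works, and for larger $\phi$ we can cut every edge.

\subsection{Parallel Flows and Shortest Paths}

We use two results for undirected graphs with $m$ edges and polynomially bounded data. In both, $\delta\ge1/\poly(\log m)$.

\begin{theorem}[\cite{HJLSW25}]\label{thm:mcf}
Suppose some feasible $\src$--$\snk$ flow has value $F$ and cost at most $B$. Then the edge values of a feasible flow with value at least $(1-\delta)F$ and cost at most $(1+\delta)B$ can be computed, with high probability, in work $m^{1+o(1)}$ and depth $m^{o(1)}$.
\end{theorem}

\noindent This is their approximate min-cost flow algorithm, with one extra edge limiting the source to $F$.

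\begin{theorem}[\cite{RGHZL22}]\label{thm:sssp}
A $(1+\delta)$-approximate shortest-path tree can be computed deterministically in work $\tilde O(m)$ and polylogarithmic depth.
\end{theorem}

\subsection{Neighborhood Covers}

The next lemma is the exponential-shift clustering of Miller, Peng and Xu \cite{MPX13}.

\begin{lemma}\label{lem:cover}
There is $\omega=O(\log N)$ such that, given lengths $b\ge1$ and $r\ge32$, we can compute in work $\tilde O(m)$ and polylogarithmic depth a family of clusters with each vertex in at most $\omega$ of them. With high probability, every cluster has a center within distance $r/16$ of all its vertices, and the vertices of every path of length at most $r$ are covered by $\omega$ clusters.
\end{lemma}
\begin{proof}
Draw independent exponential shifts $\tau_z$ with mean $\rho=\Theta(r/\log N)$, so that all are below $r/40$ with high probability. Join a new root to each $z$ by an edge of length $r/32-\tau_z$. Compute a $(1+\log^{-2}N)$-approximate shortest-path tree, and take the subtrees below the root as clusters. Their radius is at most $r/16$.

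Fix a vertex $a$. By memorylessness, the two smallest values of $\dist_b(a,z)-\tau_z$ differ by more than $\rho$ with probability at least $1/e$. The additive error of the tree is below $\rho/2$, so in this case the ball of radius $\rho/4$ around $a$ lies in one cluster. After $O(\log N)$ repetitions, every such ball lies in a cluster with high probability. A path of length $r$ is covered by $O(\log N)$ of these balls.
\end{proof}

\section{Algorithm: Flow-Cut Pairs in Low Depth}\label{sec:flows}

In this section we compute a version of the cutmatches of \cite{HHS23} at a cost that does not depend on the length bound. Our walks may have many edges, so we store them implicitly. A family of walks is \emph{compact} if we know their endpoints and can do the following in work $\tilde O(m)$ and polylogarithmic depth: compute all $x(P)$ for given lengths $x$, and compute all $\sum_Pg(P)\chi_P(e)$ for given coefficients $g$. The decomposition below follows the shortcutting idea of \cite{AKL+24}.

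\begin{lemma}\label{lem:walks}
Suppose we are given $\tau>0$ and the edge values of an $\src$--$\snk$ flow of value $F$, whose sum is at most $N^{O(1)}\tau$. In work $\tilde O(m)$ and polylogarithmic depth we can compute a flow on a compact family of at most $m$ $\src$--$\snk$ walks, none with $\src$ or $\snk$ in its interior. It uses no edge more than the given flow does, and with high probability its value is at least $F-\tau$.
\end{lemma}
\begin{proof}
We maintain \emph{pieces}, which are directed walks with values. Initially they are the edges carrying flow. In one step, discard the closed pieces. Color $\src,\snk$ blue, and color every other vertex red or blue uniformly at random. At each red vertex, lay out the pieces arriving from blue vertices as consecutive intervals starting at $0$, and do the same for the pieces leaving to blue vertices. Split at all interval endpoints, and concatenate the two pieces wherever both are present. This does not increase the number of pieces.

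Let $\mu_v$ be the value entering $v\notin\{\src,\snk\}$, which equals the value leaving it. With probability at least $1/2$, at least half of the entering value comes from blue vertices, and the same holds for the leaving value. Both events are increasing in the blue set, so by Harris's inequality they hold together with probability at least $1/4$. They are independent of the color of $v$. Hence $\mu_v$ falls by at least $\mu_v/16$ in expectation. After $O(\log N)$ steps, $\sum_v\mu_v\le\tau$ with high probability, and the $\src$--$\snk$ pieces then have value at least $F-\tau$.

Each piece points to at most two pieces of the previous step. A sweep through these $O(\log N)$ layers, in one direction or the other, performs the two operations.
\end{proof}

\begin{lemma}[Flow-Cut Pairs]\label{lem:flow}
Suppose we are given lengths $d\ge1$, capacities $c$, disjoint sets of sources and sinks with weights $A$, and $r\ge32$. Let $\lambda=\log_2(6r)$. In work $m^{1+o(1)}$ and depth $m^{o(1)}$ we can compute a flow $f$ on a compact family of $\tilde O(m)$ source--sink walks, a cut $y\ge0$, and a set $Z$ of \emph{flagged} terminals such that:
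\begin{enumerate}
\item $f$ is feasible for $c$, its walks have $d$-length at most $3r$, and each terminal $u$ is an endpoint of at most $A(u)$ flow;
\item $\sum_ec_ey_e\le3\lambda r\val(f)$ and $\sum_{u\in Z}A(u)\le12\lambda\val(f)$;
\item with high probability, every path from an unflagged source to an unflagged sink has $(d+y)$-length more than $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Join each source $u$ to a new vertex $\src$, and each sink $u$ to a new vertex $\snk$, by an edge of length $1$ and capacity $A(u)$. Let $\mathrm{OPT}(\theta)$ be the largest value of a feasible $\src$--$\snk$ flow on walks of current length at most $\theta$. Let $\delta=\Theta(1/\log N)$ be small enough.

\emph{One step.} We find a feasible flow of value at least $\delta\,\mathrm{OPT}(\theta)/2$ on walks of length at most $(1+6\delta)\theta$. For every power of two $F$ in a polynomial range, apply Theorem~\ref{thm:mcf} with the lengths as costs and $B=\theta F$. Discard the result if it is infeasible. Otherwise apply Lemma~\ref{lem:walks} with $\tau=\delta F/2$, and keep the walks of length at most $(1+6\delta)\theta$. If $F\le\mathrm{OPT}(\theta)$, Markov's inequality shows that the value kept is at least
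\[
\Big(1-\delta-\frac\delta2-\frac{1+\delta}{1+6\delta}\Big)F\ge\delta F .
\]
We take the best result over all $F$.

\emph{Length updates.} Let $\theta_w=3r/(1+6\delta)^{w-1}$. We run $O(\log N)$ windows, and choose $\delta$ so that all thresholds used are at least $2r$. Window $w$ consists of $\lceil4\lambda/\delta\rceil$ steps with threshold $\theta_{w+1}$. After each step, as in \cite{GK07}, we multiply the length of each edge by $1+x\ge2^x$, where $x\le1$ is its congestion in that step. An edge is used only while its length is at most $3r$. So its total congestion over all steps is at most $\lambda$.

Let $V_w$ be $\mathrm{OPT}(\theta_w)$ at the start of window $w$. Lengths only increase, so each step of the window has value at least $\delta V_{w+1}/2$. The sum of these steps, divided by $\lambda$, is a candidate for $V_w$. Hence $V_{w+1}\le V_w/2$. After $O(\log N)$ windows this is below the smallest capacity, so no $\src$--$\snk$ path of length at most $2r$ remains.

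Let $f$ be the sum of all steps divided by $\lambda$, and let $y$ be the total length increase. Flag the terminals whose new edge has $y\ge r/4$. A step of value $F$ raises $\sum_ec_ey_e$ by at most $3rF$, which gives (2). Finally, $2r-2-r/2>r$ gives (3).
\end{proof}

A step can also be done by the $h$-length flow algorithm of \cite[Theorem 3.1]{HHS23}, after rounding lengths up to multiples of $\delta$. This replaces the $m^{o(1)}$ factors in Theorem~\ref{thm:main} by $\poly(h)$, which is better when $h$ is small.

\section{Algorithm: Runs and Schedules}\label{sec:alg}

Our algorithm computes a \emph{schedule}, which is a sequence of length functions. A \emph{run} is a randomized procedure that reads the schedule and builds routes. The algorithm learns about the distribution of runs by sampling them.

\subsection{Parameters}

Let $k\ge2$ be an integer with $(\log_2N)^k\le N^{1/k}$. The \emph{scales} are the powers of two $r$ with $32\le r<64h$. There are \emph{levels} $0,\dots,J$ and \emph{phases} $1,\dots,I$. Let $S$ be the number of (scale, level) pairs. For a large integer constant $c_1$, set
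\begin{align*}
K&=\lceil N^{1/k}\rceil,& J&=4k+1,& I&=c_1k,\\
\Delta&=\lceil12K\ln N\rceil,& \Gamma&=IJ\omega(2\Delta+1),& R&=\lceil200\Delta^2\ln N\rceil,\\
q&=\lceil4\log_2N\rceil,& \eta&=1/(100q),& \sigma&=1/(80I^2\omega),\\
L&=400qIS,& \Lambda&=100L^3,& T&=\lceil400qL^2\Lambda\Gamma^2RK/\sigma\rceil .
\end{align*}
Let $w_j=\Lambda^{-j}$ for $j<J$ and $w_J=\Lambda^{-J}/(\Gamma T)$. Let $\gamma_i=\gamma_0\Lambda^i$, where $\gamma_0$ is chosen in Section~\ref{sec:final}.

Since $N$ is large, $I\le\log_2N\le\sqrt K$ and $\Lambda=\poly(\log N)$. Therefore $T$ and $1/w_J$ are $K^{O(1)}$, with exponents that do not depend on $c_1$. Also $\Lambda^I=K^{O(1)}$.

Phase $i$ of a schedule has rounds $t=1,\dots,t_i$, where $t_i\le T$. Round $t$ has lengths $d_{i,t}=b_i+p_{i,t}$, where $p_{i,t}\ge0$ is the \emph{price}. Write $d_i=d_{i,t_i}$. The base lengths are
\[
b_1=\ell,\qquad b_{i+1}=d_i+\bar y_i,
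\]
where $\bar y_i\ge0$ is the \emph{test cut}. For each $i<I$ and each scale $r$, the schedule also holds a cover $\mathcal N_i$, obtained from Lemma~\ref{lem:cover} with lengths $b_{i+1}$.

\subsection{Runs}

A run does the following at every scale $r$, in parallel.

\paragraph*{Items and Links.} An \emph{item} sits at a vertex of $\supp(A)$. Items of levels $j<J$ are called \emph{tokens}, and items of level $J$ are called \emph{ports}. An item is \emph{active} or inactive. Once active, it stays active until it dies or the phase ends. A \emph{link} is a walk $P$ with a value $f(P)>0$ that joins two items of the same level. It is \emph{fresh} during the phase that created it and \emph{old} afterwards.

\paragraph*{Tokens.} Every token has a \emph{label}, which is a vertex. Initially each $u\in\supp(A)$ holds an active level-$0$ token labeled $u$. These tokens never die.

For each phase $i$, level $j<J-1$ and label $z$, there is an independent coin $\xi_{i,j}(z)$ that equals $1$ with probability $1/K$. Let $P$ be a level-$j$ link created in phase $i$ between tokens at $u$ and $v$. It is \emph{marked for $u$} independently with probability $f(P)/A(u)$. It is \emph{usable for $u$} if it is marked for $u$ and the label $z$ of the token at $v$ has $\xi_{i,j}(z)=1$. Links of level $J-1$ are never usable.

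A token may be \emph{attached} to one usable link, its \emph{parent link}. It then has a \emph{child}: a token of the next level at the same vertex, carrying the label of the link's other endpoint. So each vertex of $\supp(A)$ holds a stack of tokens, and its \emph{top token} is unattached.

\paragraph*{Cells and Ports.} At the end of a phase some top tokens are \emph{settled} into \emph{cells}, as described below. Each cell $X$ has a fixed \emph{territory} $\Ter(X)\subseteq V$. A token at $u$ in cell $X$ has a port $(u,Y)$ for every other cell $Y$ with $u\in\Ter(X)\cap\Ter(Y)$. A port dies when its token dies.

\paragraph*{Fullness.} A token at $u$ is \emph{full} if its fresh links have total value at least $\Delta A(u)$. It has \emph{saturated} label $z$ if its fresh links to tokens labeled $z$ have total value at least $A(u)$. A port at $u$ is \emph{full} if its fresh links have total value at least $A(u)$.

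\paragraph*{A Round.} Round $t$ of phase $i$ has three steps.
\begin{enumerate}
\item \textbf{Prune.} Call a link \emph{overlong} if $d_{i,t}(P)>(12+i/I)r$. Delete every old overlong link. Delete each fresh overlong link independently with probability $\eta$.
\item \textbf{Repair.} For $j=0,\dots,J-1$ in order, do the following.
\begin{enumerate}
\item Delete the level-$j$ links that have a dead endpoint.
\item If a level-$j$ token has lost its parent link, its child dies. The token itself, if alive, becomes active.
\item Each active unattached level-$j$ token that has a usable fresh link attaches to the oldest one. Its new child is active.
\end{enumerate}
Then delete the links of dead ports. A port at $u$ becomes active if the old links it has lost in this phase have total value more than $A(u)/(2I)$.
\item \textbf{Augment.} For each level, apply Lemma~\ref{lem:flow} with lengths $d_{i,t}$, and add the resulting walks as links.
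\begin{enumerate}
\item At level $j<J$, use capacities $\gamma_iU/w_j$. As in color-coding \cite{AYZ95}, independently color each label red with probability $1/(4\Delta)$, blue with probability $1/(4\Delta)$, and otherwise leave it uncolored. The sources are the active non-full tokens that have a red label and have saturated no blue label. The sinks are defined in the same way with the colors exchanged.
\item At level $J$, use the disjoint union of the graphs $G[\Ter(X)\cap\Ter(Y)]$ over all ordered pairs of distinct cells, with capacities $\gamma_iU/(w_J\Gamma^2)$. In the copy for $(X,Y)$, the sources are the active non-full ports $(u,Y)$ of tokens in $X$. The sinks are all non-full ports $(v,X)$ of tokens in $Y$.
\end{enumerate}
\end{enumerate}

\paragraph*{The End of a Phase.} Round $t_i$ stops after its Repair step. If $i=I$, the run ends. Otherwise it continues as follows.
\begin{enumerate}
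\item \textbf{Probe.} Make the flow calls of the Augment step $R$ times independently, without adding any links. Let $y_i$ be the sum of the cuts returned, over all calls, copies, levels and scales. Flagged items are active in the next phase, and all other items become inactive.
\item \textbf{Settle.} Every token that was active at the probe, is unattached and was not flagged is now settled. Newly settled tokens with the same level and label form a new cell.
\item \textbf{List.} For each level, repeat the following $\lceil80\Delta\ln N\rceil$ times. Sample each new cell of that level with probability $1/(4\Delta)$. Compute a $2$-approximate shortest-path forest under $d_i+y_i$, rooted at the tokens of the sampled cells. Each vertex $a$ at tree distance at most $r/2$ adds the cell of its root to the set $\mathcal L_i(a)$, unless this set already has $2\Delta+1$ cells of that level.
\item \textbf{Create Ports.} For a new cell $X$, let $\Ter(X)$ be the union of the clusters of $\mathcal N_i$ whose center $a$ has $X\in\mathcal L_i(a)$. Create the ports that this defines. The ports of newly settled tokens are active in the next phase.
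\end{enumerate}

The following facts are immediate from these rules.
\begin{itemize}
\item[(F1)] After a Repair step, every token is active, attached or settled. A settled token stays unattached and in its cell until it dies.
\item[(F2)] Each vertex lies in at most $\Gamma$ territories. So a token has at most $\Gamma$ ports, and an edge has at most $\Gamma^2$ copies at level $J$.
\item[(F3)] The fresh links of a token at $u$ have total value at most $(\Delta+1)A(u)$, and at most $2A(u)$ per label. The fresh links of a port at $u$ have total value at most $3A(u)$. Each fresh link has an active endpoint.
\item[(F4)] At one scale and level $j$, one Augment step sends at most $\gamma_iU_e/w_j$ flow over $e$.
\end{itemize}

\subsection{Schedules}

The \emph{load} of edge $e$ in a run during phase $i$ is
\[
\frac{\eta}{S\gamma_iU_e}\sum_{P\text{ fresh}}w_{j(P)}f(P)\chi_P(e),
\]
where the sum covers all scales and $j(P)$ is the level of $P$. By (F4), a round raises the load by at most $\eta$. Let $M=\Theta(T^2\log N)$. We build phase $i$ as follows, drawing new independent runs every time.
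\begin{enumerate}
\item \textbf{Set Prices.} For $t=1,\dots,T$, sample $M$ runs up to the start of round $t$, and let $\hat z_t(e)$ be their average load. Set $p_{i,t}(e)=\hat z_t(e)^q$ if $\hat z_t(e)\ge1/2$, and $p_{i,t}(e)=0$ otherwise.
\item \textbf{Stop.} If $i=I$, set $t_I=1$ and finish. Otherwise choose $t_i$ uniformly from $\{1,\dots,T\}$.
\item \textbf{Test.} Sample $M$ \emph{test runs} through the probe of phase $i$. Let $\bar y_i$ be $1/\sigma$ times the average of their cuts $y_i$. Then compute the covers.
\end{enumerate}
Since $p_{I,1}=0$, the final lengths are $b_I$.

Unless we say otherwise, probabilities below refer to one run, drawn independently of a fixed schedule. Let $z_t(e)$ be the expected load at the start of round $t$. Call phase $i$ \emph{accurate} if $|\hat z_t(e)-z_t(e)|\le\eta$ for all $e$ and $t\le T$, and all earlier phases are accurate. Loads lie in $[0,T\eta]$. By Hoeffding's inequality, with high probability over the schedule all phases are accurate.

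\section{Runs Have Low Expected Congestion}

In this section we route demands along the links of a run. The key fact is that links are chosen without regard to the coins that make them usable.

\begin{lemma}\label{lem:indep}
Fix a scale, a phase $i$ and a level $j<J-1$. Condition on all random choices except the coins $\xi_{i,j}$ and the marks of the level-$j$ links created in phase $i$. This determines these links, their deletion times, and which level-$j$ tokens are active during phase $i$. In particular, each such link $P$ is usable for an endpoint $u$ with conditional probability $f(P)/(KA(u))$.
\end{lemma}
\begin{proof}
No level reads the state of a higher level, and the births, deaths and labels of level-$j$ tokens are decided by lower levels. A level-$j$ token is active in phase $i$ because it was active at the start, was born, or lost an old parent link. Losing a fresh parent link activates nothing, since that token is already active. None of these causes involves the excluded choices. The Augment step reads only the active tokens, their labels and their fresh links. In any phase, a link is deleted only because of its length or the death of an endpoint.
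\end{proof}

Every token has a \emph{route} from its vertex to its label. The route of a level-$0$ token is empty. The route of a child is the parent link that created it, followed by the route of that link's other endpoint. After a Repair step, all links on the route of a live token are present.

\begin{definition}[Served Pair]
Let $u\ne v$ be in $\supp(A)$. A finished run \emph{serves} $(u,v)$ at scale $r$ if their top tokens are settled, in cells $X$ and $Y$, and one of the following holds: $X=Y$; the port $(u,Y)$ has links of total value at least $A(u)/2$; or the port $(v,X)$ has links of total value at least $A(v)/2$.
\end{definition}

If $X=Y$, we send flow between $u$ and $v$ along their two routes. In the second case, we split the flow among the links of $(u,Y)$ in proportion to their values. Each link ends at a token of $Y$. From there the flow follows that token's route, and then the route of $v$ backwards. The third case is symmetric.

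\begin{lemma}\label{lem:cong}
Fix a schedule, a scale $r$ and an $A$-respecting demand. The flow that routes its served pairs uses walks of $b_I$-length at most $26Jr$. The expected amount it sends over any edge $e$ is at most $K^{O(1)}\gamma_0U_e$.
\end{lemma}
\begin{proof}
Each walk consists of at most $2J$ links. In phase $I$ all links are old, so after pruning each has length at most $13r$.

The demand incident to a vertex $u$ is at most $2A(u)$. So a level-$J$ link $P$ carries at most $4f(P)$ for each of its two ports. By (F2) and (F3), the route of the top token at $v$ is used by at most $(2+12I\Gamma)A(v)$ flow. For the lower levels it therefore suffices to bound the flow in which each $v$ sends $A(v)$ along the route of its top token.

Let $m_j(v)$ be the amount of this flow that reaches the final level-$j$ token at $v$, or $0$ if there is none. Then $m_{J-1}(v)\le A(v)$. For $j<J-1$,
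\[
m_j(v)\le A(v)+\sum_{P}\mathbf 1[P\text{ is usable for }u]\cdot m_{j+1}(u),
\]
where $P$ ranges over the final links of this token and $u$ is the other endpoint of $P$. Let $\mathcal G_j$ denote all random choices of levels below $j$. We claim that
\[
\E[m_j(v)\mid\mathcal G_j]\le(2L)^{J-1-j}A(v).
\]
Use downward induction on $j$. The indicators are determined by $\mathcal G_{j+1}$, so we may replace $m_{j+1}(u)$ by $(2L)^{J-2-j}A(u)$. By Lemma~\ref{lem:indep} and (F3), the links of one phase contribute at most $(\Delta+1)A(v)/K$ to $\E[\sum_P\mathbf 1[P\text{ is usable for }u]A(u)\mid\mathcal G_j]$. Since $I(\Delta+1)/K\le L$, the claim follows.

By the same computation, the expected flow over $e$ on level-$j$ links is at most $(2L)^J\cdot\E\sum_P2f(P)\chi_P(e)$. By (F4), the sum of $f(P)\chi_P(e)$ over all links ever created is at most $IT(J+1)\gamma_IU_e/w_J$. This is $K^{O(1)}\gamma_0U_e$, and $(2L)^J=K^{O(1)}$.
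\end{proof}

\section{The Backlog Decreases Geometrically}

In this section we show that the last phases have nothing left to do and that the total length increase is small.

At scale $r$, define the \emph{weight} of a level-$j$ link to be $rw_jf(P)$. A level-$j$ token at $u$ has weight $rw_jKA(u)$, and a port at $u$ has weight $rw_JA(u)$. By (F3), the links of an item, from all phases together, weigh at most $L$ times as much as the item.

\begin{definition}[Backlog]
The \emph{backlog} $B_i$ is the sum of three terms, with weights summed over all scales:
\begin{enumerate}
\item the expected weight of the items active at the start of phase $i$;
\item the expected weight of the links that were overlong in the last round of phase $i-1$ and survived it;
\item $\gamma_i\vol(\bar y_{i-1})$.
\end{enumerate}
For $i=1$ the last two terms are zero, so $B_1\le128hK|A|$.
\end{definition}

Fix an accurate phase $i$, and let it run for all $T$ rounds. Consider the following expected total weights:
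\begin{itemize}
\item $\add$, of the links added, and $\prune$, of the fresh links deleted by Prune steps;
\item $\old$, of the old links deleted for any reason;
\item $\act$, of the items that are ever active, and $\dead$, of the items that die.
\end{itemize}
All five are finite. Let $p^*(e)=\max_tp_{i,t}(e)$.

\subsection{Prices Are Paid for by Added Links}

\begin{lemma}\label{lem:potential}
We have $z_t(e)\le2$ for all $e$ and $t$. Moreover, $\prune\le\add/2$ and $\gamma_i\vol(p^*)\le\add$.
\end{lemma}
\begin{proof}
If $z_t(e)\ge1.9$, then $p_{i,t}(e)\ge1.8^q>192h>3r$ for every scale $r$, so no link through $e$ is added. Since a round adds at most $\eta$ to the load, $z_t(e)\le2$.

Let $\Pi(z)=z^{q+1}/(q+1)$, and fix $e$. Let $z_t^+$ and $z_t^-$ be the expected load added and pruned in round $t$. Then $z_t^+\le\eta$ and $z_t^-\le\eta z_t\le2\eta$. Other deletions only lower the load, so
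\begin{equation}\label{eq:step}
\Pi(z_{t+1})-\Pi(z_t)\le\Pi(z_t+z_t^+-z_t^-)-\Pi(z_t)=\zeta_t^q\,(z_t^+-z_t^-)
\end{equation}
for some $\zeta_t\ge0$ within $3\eta$ of $\hat z_t$. If $\hat z_t\ge1/2$, then $\zeta_t^q$ lies between $0.9\,p_{i,t}(e)$ and $1.1\,p_{i,t}(e)$. Otherwise the price is $0$ and $\zeta_t^q\le1$. In both cases,
\[
0.9\,p_{i,t}(e)\le\zeta_t^q\le1.1\,d_{i,t}(e).
\]
An added link has $d_{i,t}(P)\le3r$, so the sum of $\zeta_t^q$ along it is at most $4r$. A pruned fresh link has $b_i(P)\le3r$ and $d_{i,t}(P)>12r$, so the sum along it is at least $8r$. Multiply \eqref{eq:step} by $U_e$ and sum over $e$ and $t$. As $z_1=0$, we get
\[
0\le\frac{\eta}{S\gamma_i}(4\,\add-8\,\prune).
\]

Finally, suppose $p_{i,t}(e)>0$. Then $z_t\ge0.49$ and $z_t^q\ge0.9\,p_{i,t}(e)$. Hence
\[
p_{i,t}(e)\le3(q+1)\Pi(z_t)\le3(q+1)\sum_{t'\le T}\zeta_{t'}^qz_{t'}^+ .
\]
Summing over $e$ gives $\gamma_i\vol(p^*)\le12(q+1)\eta\,\add/S\le\add$.
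\end{proof}

\subsection{The Work of a Phase Is Proportional to Its Backlog}

\begin{lemma}\label{lem:phase}
Both $\add$ and $\act$ are at most $21L^2B_i$.
\end{lemma}
\begin{proof}
We prove four inequalities and then combine them.

\emph{Added links.} An added link is pruned, loses an endpoint, or remains at an active item at the end. So $\add\le\prune+L(\act+\dead)$. By Lemma~\ref{lem:potential},
\begin{equation}\label{eq:add}
\add\le2L(\act+\dead).
\end{equation}

\emph{Old links.} A pruned old link either is counted in the second term of $B_i$ or has $(\bar y_{i-1}+p^*)(P)>r/I$. Each earlier phase ended with expected load at most $2$. Therefore
\[
\E\sum_{P\text{ old}}w_{j(P)}f(P)\chi_P(e)\le\sum_{i'<i}\frac{2S\gamma_{i'}U_e}{\eta}\le\frac{4S\gamma_iU_e}{\eta\Lambda}.
\]
By Markov's inequality and $L=4IS/\eta$, links of the second kind have expected weight at most $(L/\Lambda)\gamma_i\vol(\bar y_{i-1}+p^*)$. Every other deleted old link has lost an endpoint. By Lemma~\ref{lem:potential},
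\begin{equation}\label{eq:old}
\old\le B_i+(L/\Lambda)\,\add+L\,\dead .
\end{equation}

\emph{Deaths.} A token dies only when the parent link that created it is deleted. Apply Lemma~\ref{lem:indep} to the phase in which a deleted level-$j$ link $P$ was created. For each endpoint $u$, the link kills a child of expected weight at most
\[
rw_{j+1}KA(u)\cdot\frac{f(P)}{KA(u)},
\]
which is $1/\Lambda$ times the weight of $P$. The ports of a token together weigh no more than the token. So
\begin{equation}\label{eq:dead}
\dead\le(4/\Lambda)(\add+\old).
\end{equation}

\emph{Activations.} A usable fresh link creates at most one child at each endpoint. By the same computation, new children contribute at most $(2/\Lambda)\add$. An old token link that is deleted activates tokens of expected weight at most twice its own. Activated ports weigh at most $4I$ times the old port links deleted. So
\begin{equation}\label{eq:act}
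\act\le B_i+(2/\Lambda)\,\add+L\,\old .
\end{equation}

Inequalities \eqref{eq:old} and \eqref{eq:dead} give $\old\le2B_i+(10L/\Lambda)\add$. With \eqref{eq:dead} and \eqref{eq:act}, this gives $\act+\dead\le5LB_i+(26L^2/\Lambda)\add$. Since $\Lambda=100L^3$, inequality \eqref{eq:add} becomes $\add\le10L^2B_i+0.52\,\add$. Both bounds follow.
\end{proof}

\begin{lemma}\label{lem:backlog}
If phase $i<I$ is accurate, then the expectation of $B_{i+1}$ over $t_i$, the test runs and the covers is at most $B_i/K$.
\end{lemma}
\begin{proof}
Let $\add_t$ and $\prune_t$ be the contributions of round $t$, and suppose $t_i=t$. The probe repeats the flow calls of round $t$ from the same state. So its flows have expected weight $R\,\add_t$. We apply Lemma~\ref{lem:flow}(2), noting that $\lambda\le q$.
\begin{itemize}
\item The flagged items have expected weight at most $12qKR\,\add_t$.
\item The ports of newly settled tokens have expected weight at most $\act/T$, by (F2) and the choice of $w_J$.
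\item The surviving overlong links are fresh, so they have expected weight at most $\prune_t/\eta$.
\item We have $\gamma_i\,\E\vol(y_i)\le3q\Gamma^2R\,\add_t$. So $\gamma_{i+1}\vol(\bar y_i)$ has expectation at most $3q\Lambda\Gamma^2R\,\add_t/\sigma$.
\end{itemize}
Averaging over $t$ and applying Lemma~\ref{lem:phase} bounds the expectation of $B_{i+1}$ by
\[
\frac{17q\Lambda\Gamma^2R}{\sigma T}\cdot21L^2B_i\le\frac{B_i}K.\qedhere
\]
\end{proof}

\section{Close Pairs Are Served}

In this section we show that a run is likely to serve any given pair that is close under the final lengths. Fix a scale $r$ throughout.

\subsection{Settled Tokens Are Sparse}

\begin{lemma}\label{lem:lists}
Fix $i<I$. With probability at least $1-\sigma$, the following holds for all vertices $a$ and $v$. If a token at $v$ is settled into cell $X$ at the end of phase $i$ and $\dist_{d_i+y_i}(a,v)\le r/4$, then $X\in\mathcal L_i(a)$.
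\end{lemma}
\begin{proof}
We first exclude a few unlikely events. A label passes a given level with probability at most $I/K\le K^{-1/2}$. So a token of level $J-1=4k$ ever exists with probability at most $nK^{-2k}\le1/N$.

Next, condition as in Lemma~\ref{lem:indep}, and consider a full token at $u$ at the time of the probe. Let its fresh links to label $z$ have value $x_zA(u)$. Then $x_z\le2$ and $\sum_zx_z\ge\Delta$. Independently for each $z$, one of these links is usable with probability at least $(1-e^{-x_z})/K\ge x_z/(3K)$. So the token is unattached with probability at most $e^{-\Delta/(3K)}\le N^{-4}$. We may therefore assume that no newly settled token is full. In particular, each has saturated fewer than $\Delta$ labels.

Now consider two active non-full tokens of one level with different labels, neither of which has saturated the other's label. One coloring makes the first a source and the second a sink with probability at least $\frac12(4\Delta)^{-2}$. Except with probability $N^{-6}$, this happens in some repetition of the probe. If both tokens are then settled, they are unflagged. By Lemma~\ref{lem:flow}(3), they are more than $r$ apart under $d_i+y_i$.

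Suppose that $g$ new cells of one level have tokens within distance $r/2$ of $a$, and pick one such token from each. In every pair of these tokens, one has saturated the other's label. So $\binom g2\le g\Delta$, that is, $g\le2\Delta+1$. Hence the size limit on $\mathcal L_i(a)$ never excludes a cell. In one trial of the List step, $X$ is the only sampled cell among these $g$ with probability at least $1/(8\Delta)$, and then $a$ records $X$. All failure probabilities sum to at most $2/N\le\sigma$.
\end{proof}

\subsection{The Test Cuts Separate Pairs That Are Often Blocked}

For $i<I$, define three events of a run.
\begin{itemize}
\item $\Far_i(a,v)$: $\dist_{d_i+y_i}(a,v)>r/4$.
\item $\Miss_i(a,v)$: a token at $v$ is settled at the end of phase $i$, into a cell that is not in $\mathcal L_i(a)$.
\item $\Blk_i(u,v)$: at the probe of phase $i$, the top tokens of $u$ and $v$ lie in distinct cells $X,Y$, and $G[\Ter(X)\cap\Ter(Y)]$ contains no $u$--$v$ path of $(d_i+y_i)$-length at most $r$.
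\end{itemize}
The probabilities of the events $\Far_i$, $\Blk_i$ and $\Miss_{i'}$ for $i'<i$ are fixed before the test runs of phase $i$ are drawn. Call the schedule \emph{well tested} if all covers satisfy Lemma~\ref{lem:cover} and, for every $i$ and every scale, the frequency of each of these events among those test runs is within $\sigma$ of its probability. There are polynomially many events and $T\ge1/\sigma$. By Hoeffding's inequality, the schedule is well tested with high probability.

\begin{lemma}\label{lem:block}
If the schedule is well tested and $\dist_{b_I}(u,v)\le r/16$, then $\sum_{i<I}\Pr[\Blk_i(u,v)]\le1/8$.
\end{lemma}
\begin{proof}
By Markov's inequality, any path $Q$ has $y_i(Q)\le\bar y_i(Q)$ in all but a $\sigma$ fraction of the test runs of phase $i$. In those runs $(d_i+y_i)(Q)\le b_{i+1}(Q)$. This holds for every $Q$, even one that depends on the test runs.

It follows that if $\dist_{b_{i+1}}(a,v)\le r/8$, then $\Far_i(a,v)$ has frequency at most $\sigma$, and so probability at most $2\sigma$. By Lemma~\ref{lem:lists},
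\begin{equation}\label{eq:miss}
\dist_{b_{i+1}}(a,v)\le r/8\quad\Longrightarrow\quad\Pr[\Miss_i(a,v)]\le3\sigma .
\end{equation}

Now fix $i$, and let $Q$ be a $u$--$v$ path with $b_I(Q)\le r/16$. For each $i'<i$, cover $Q$ by at most $\omega$ clusters of $\mathcal N_{i'}$ that meet it. Since $b_{i'+1}\le b_I$, their centers $a$ are within $b_{i'+1}$-distance $r/8$ of both $u$ and $v$. By \eqref{eq:miss}, each event $\Miss_{i'}(a,u)$ and $\Miss_{i'}(a,v)$ has frequency at most $4\sigma$ among the test runs of phase $i$.

If none of these events occurs, then $Q$ lies in the territory of any cell that contains a token of $u$ or $v$ at the probe. If also $y_i(Q)\le\bar y_i(Q)$, then $\Blk_i(u,v)$ does not occur. So $\Blk_i(u,v)$ has frequency at most $\sigma+8I\omega\sigma$. Its probability is at most $10I\omega\sigma=1/(8I)$.
\end{proof}

\begin{lemma}\label{lem:served}
Suppose the schedule is accurate and well tested, and that $21L^2(B_{I-1}+B_I)\le w_J/8$. If $u\ne v$ are in $\supp(A)$ and $\dist_{b_I}(u,v)\le r/16$, then a run serves $(u,v)$ with probability at least $1/2$.
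\end{lemma}
\begin{proof}
Every item has weight at least $w_J$. By Lemma~\ref{lem:phase}, with probability at least $7/8$ no item is active in phase $I-1$ or $I$. With probability at least $7/8$, all flow calls satisfy Lemma~\ref{lem:flow}(3). By Lemma~\ref{lem:block}, with probability at least $7/8$ no $\Blk_i(u,v)$ occurs. Assume all three.

By (F1), the final top tokens of $u$ and $v$ are settled, in cells $X$ and $Y$. Suppose $X\ne Y$. Let $i_0$ be the first phase that starts with both cells present. Only active tokens are settled, so $i_0\le I-1$. Since $\Blk_{i_0}(u,v)$ does not occur, $u$ and $v$ lie in both territories. Hence the ports $(u,Y)$ and $(v,X)$ exist, and the one belonging to the later cell is active in phase $i_0$.

Let $i\le I-2$ be the last phase in which either port is active, and say $(u,Y)$ is active in it. Neither port is flagged by the probe of phase $i$, as it would then be active in phase $i+1$. Suppose neither is full at this probe. Then they are an unflagged source and an unflagged sink in the copy for $(X,Y)$, and Lemma~\ref{lem:flow}(3) implies $\Blk_i(u,v)$. So one of them is full. It is never active again, so in each later phase it loses links of value at most $1/(2I)$ times the $A$-value of its vertex. It therefore ends with at least half of that value.
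\end{proof}

\section{Algorithm: Decompositions from Schedules}\label{sec:final}

We now combine the previous three sections.

\mainThm*
\begin{proof}
\emph{A good schedule.} By Lemma~\ref{lem:backlog}, the expectation of $B_i$ over schedules, counted only when phase $i-1$ is accurate, is at most $B_1K^{1-i}$. Recall that $B_1\le128N^2K$ and $1/w_J=K^{O(1)}$. So for a large enough $c_1$, Markov's inequality shows that the hypotheses of Lemma~\ref{lem:served} hold with high probability.

Let $x=b_I-\ell=\sum_{i<I}(p_{i,t_i}+\bar y_i)$. For an accurate schedule, Lemmas~\ref{lem:potential} and~\ref{lem:phase} give
\[
\gamma_0\vol(x)\le\sum_{i<I}(21L^2B_i+B_{i+1}).
\]
So $\vol(x)=O(L^2B_1/\gamma_0)$ with probability at least $1/2$. We build $O(\log N)$ independent schedules and keep the one with the smallest $\vol(x)$. With high probability it satisfies the hypotheses of Lemma~\ref{lem:served} and has $\vol(x)\le K^{O(1)}h|A|/\gamma_0$.

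\emph{The decomposition.} Let $s=2^{12}J$, and output
\[
C(e)=\min\Big\{1,\frac{\lfloor x_e\rfloor}{hs}\Big\}.
\]
Lengths in $G-C$ are at most $b_I$. Conversely, a path of length at most $h$ in $G-C$ has no edge with $C(e)=1$. Since $\ell\ge1$, its $b_I$-length is at most twice its length in $G-C$.

\emph{Expansion.} Let $1\le h'\le h$, and let $D$ be an $A$-respecting $h'$-length demand in $G-C$. Choose the scale $r\in[32h',64h')$. Every pair of $D$ is within $b_I$-distance $r/16$, so by Lemma~\ref{lem:served} it is served with probability at least $1/2$. Route each pair by its expected flow conditioned on being served. This choice does not depend on the rest of $D$.

By Lemma~\ref{lem:cong}, this routes $D$ on walks of length at most $26Jr\le h's/2$, with congestion at most $K^{c_2}\gamma_0$ for a constant $c_2$. Set $\gamma_0=1/(2\phi K^{c_2})$. By Lemma~\ref{lem:route}, $A$ is $(h',s)$-length $\phi$-expanding in $G-C$. Moreover,
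\[
|C|\le\vol(x)/(hs)\le K^{O(1)}\phi|A|.
\]

\emph{Work and depth.} We sample $K^{O(1)}$ runs. Each makes $K^{O(1)}$ calls to Lemma~\ref{lem:flow} and Theorem~\ref{thm:sssp}, on graphs with $O(\Gamma^2m)$ edges. Its links form $K^{O(1)}$ compact families, so their lengths and loads can be computed without listing the walks. The remaining steps use only sorting and prefix sums. The work is thus $m^{1+o(1)}K^{O(1)}$ and the depth is $n^{o(1)}K^{O(1)}$.

Finally, take $k=\lceil c_3/\eps\rceil$, with the constant $c_3$ large enough that every factor $K^{O(1)}$ above is at most $n^\eps$. Then $s=O(1/\eps)$. The requirement $(\log_2N)^k\le N^{1/k}$ holds when $\eps\ge c\sqrt{\log\log n/\log n}$ for a large enough $c$.
\end{proof}

\section{Optimality of the Trade-Off}

For completeness, we give the standard high-girth argument showing that the length slack cannot be improved by more than a constant factor.

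\begin{theorem}\label{thm:lower}
For all integers $s\ge1$ and $g\ge3$, there is a graph on at most $g^{s+2}$ vertices in which every $(\le1,s)$-length $(1/g)$-expander decomposition for $A=\deg$ has cut slack at least $g/(2s)$.
\end{theorem}
\begin{proof}
By \cite{ES63}, there is a $g$-regular graph with girth at least $s+2$ and at most $g^{s+2}$ vertices. Give it unit lengths and capacities, and let $C$ be a decomposition.

Suppose $C(e)=0$ for an edge $e=uv$. The demand with $g$ units in each direction between $u$ and $v$ is $A$-respecting and $1$-length in $G-C$. Every other $u$--$v$ path has more than $s$ edges. So fully cutting $e$ has size $1$ and separates $2g$ units, which contradicts $(1/g)$-expansion. Hence $C(e)\ge1/s$ for all $e$, and $|C|\ge m/s=\frac{g}{2s}\cdot\frac{|A|}{g}$.
\end{proof}

These graphs need cut slack at least $n^{1/(s+2)}/(2s)$. For $\eps$ in the range of Theorem~\ref{thm:main}, cut slack $n^\eps$ therefore requires $s=\Omega(1/\eps)$.

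\end{document}
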